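\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\F{\mathbb F}
\def\E{\mathbb E}
\def\cQ{\mathcal Q}
\def\wt{\widetilde}
\def\wh{\widehat}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\begin{document}
\title[Random polynomials with prescribed support]{Irreducibility of random polynomials with prescribed support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be an arbitrary set of $k$ integers in $[1,N]$.
We prove that $1+\sum_{s\in S}\pm x^s$, with independent random signs, is irreducible with probability $1-O((\log N)^{7/2}k^{-1/2})$, and that the same holds for $0,1$ coefficients.
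If $S$ has polynomial growth, as the squares do, the error term improves to the optimal $O(k^{-1/2})$.
The proof uses the recently obtained zero-free half-plane for Dedekind zeta functions.
\end{abstract}
\maketitle

\section{Introduction}

Odlyzko and Poonen \cite{OP} conjectured that a polynomial of large degree with constant term $1$ and independent uniform $0,1$ coefficients is irreducible with probability tending to $1$.
After early work of Konyagin \cite{Kon}, this was proved in \cite{BV19} under the Riemann hypothesis for Dedekind zeta functions, and very recently in \cite{Kog} with no hypothesis.
For other coefficient laws and for Galois groups, see \cite{BSK}, \cite{BSKK} and \cite{BBK}.
In these models essentially every coefficient is random.

At the other extreme is the theory of lacunary polynomials.
Schinzel showed that a $0,1$ polynomial with a fixed number of terms is irreducible apart from cyclotomic factors for almost all choices of its exponents, see \cite{Sch} and \cite{FK}.
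Kalogirou \cite{Kal} proved that cyclotomic factors become rare when first the degree and then the number of terms tend to infinity.
These results average over the exponents, so they give no information about a set of exponents chosen in advance.

The closest earlier work on a fixed sparse set of random coefficients is that of Varj\'u and Xu \cite{VX}.
They treated polynomials with random multiplicative coefficients by using only the coefficients indexed by large primes.
Their argument needs the set of random positions to contain many long arithmetic progressions.
The squares contain no progression of length four, and we know of no earlier result, conditional or not, on the irreducibility of $\sum_{n\le k}\pm x^{n^2}$ for most choices of signs.

Here we study the Odlyzko--Poonen problem on an arbitrary set of exponents.
For a finite set $S\subset\Z_{\ge1}$, we put
\[
P_S(x)=1+\sum_{s\in S}X_sx^s,
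\]
where the $X_s$ are independent, and are either all uniform on $\{0,1\}$ or all uniform on $\{-1,1\}$.
Our main result holds in both models, and it requires no structure of $S$.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that for every $N\ge2$ and every set $S\subset\{1,\ldots,N\}$ with $k\ge1$ elements,
\[
\P[P_S\text{ is irreducible over }\Z]\ge 1-C(\log N)^{7/2}k^{-1/2}.
\]
If $N\le k^A$, then this probability is at least $1-C(A)k^{-1/2}$, where $C(A)$ depends only on $A$.
\end{theorem}

Thus $P_S$ is irreducible with probability tending to $1$ whenever its degree is $\exp(o(k^{1/7}))$.
The second bound cannot be improved in general, since in the $\pm1$ model with $k$ odd we have $P_S(1)=0$ with probability comparable to $k^{-1/2}$.

The analytic input of this paper is the theorem of Cureton and Thorner \cite{CT} that no Dedekind zeta function vanishes in the half-plane $\operatorname{Re}s>31/32$; see also \cite{Liu}.
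These are recent preprints, and we use their conclusion only through Theorem \ref{th:PIT} below.
Any zero-free half-plane $\operatorname{Re}s>\theta$ with $\theta<1$ common to all number fields would serve equally well.
As far as we know, our results are new even under the Riemann hypothesis for Dedekind zeta functions.

The coefficients outside $S$ need not vanish.
We call an irreducible polynomial of positive degree \emph{non-cyclotomic} if its roots are neither $0$ nor roots of unity.
The \emph{non-cyclotomic part} of a polynomial is the product of its non-cyclotomic irreducible factors, taken with multiplicity.
We will deduce Theorem \ref{th:main} from the following result, in which all but a few coefficients are prescribed arbitrarily.

\begin{theorem}\label{th:prescribed}
Let $N\ge2$, and let $S\subset\{0,\ldots,N\}$ have $k\ge1$ elements.
Let $F\in\Z[x]$ have degree at most $N$, and let $b$ be a non-zero integer.
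Suppose that $b$ and the coefficients of $F$ are at most $e^N$ in absolute value.
Let
\begin{equation}\label{eq:P}
P(x)=F(x)+b\sum_{s\in S}\delta_sx^s,
\end{equation}
where the $\delta_s$ are independent and uniform on $\{0,1\}$.
Then the non-cyclotomic part of $P$ is irreducible with probability at least
\[
1-C(\log N)^{7/2}k^{-1/2},
\]
where $C$ is absolute.
If $N\le k^A$, then this probability is at least $1-C(A)(\log k)^3k^{-3/2}$.
\end{theorem}

A power of $\log N$ is the right order for the number of random coefficients.
We will see at the end of Section \ref{sc:proof-prescribed} that the conclusion can fail for every outcome when $k$ is a small multiple of $\log N$.

We record two consequences.
The first concerns polynomials in which only one short block of coefficients is free.

\begin{corollary}\label{cr:block}
In the setting of Theorem \ref{th:prescribed}, suppose that $F(0)\neq0$ and that $S$ consists of $k$ consecutive positive integers.
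Then $P$ is irreducible over $\Q$ with probability at least $1-C(\log N)^{7/2}k^{-1/2}$.
\end{corollary}

The second concerns several variables.
For $\pm1$ coefficients on a full square of monomials in two variables, irreducibility was proved in \cite{BSK17}.

\begin{corollary}\label{cr:several}
Let $S$ be any set of $k\ge 1$ non-constant monomials of total degree at most $D$ in $y_1,\ldots,y_n$, and let $X_\mu$ for $\mu\in S$ be as in either of the two models.
Then $1+\sum_{\mu\in S}X_\mu\mu$ is irreducible over $\Z$ with probability at least $1-C(\log 2kD)^{7/2}k^{-1/2}$.
The constant $C$ is absolute.
\end{corollary}

We have not been able to remove the degree from Theorem \ref{th:main} altogether, although our bound for cyclotomic factors in Proposition \ref{pr:cyclotomic} does not involve it.

\begin{problem}
Does the probability that $P_S$ is irreducible tend to $1$ as $|S|\to\infty$, uniformly over all finite sets $S$?
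\end{problem}

\subsection{Outline of the proof}

We start from the principle of \cite{BV19} that the number of distinct irreducible factors of a polynomial is close to its average number of roots in $\F_q$, where $q$ is a random prime whose size is a fixed power of $N$.
As in \cite{VX}, we detect repeated factors by also counting double roots.
We therefore have to understand the distribution of $P(a)$ and of $(P(a),P'(a))$ for $a\in\F_q$.

In \cite{BV19} and \cite{VX}, equidistribution is proved for each $a$ outside a small exceptional set.
The proofs use linear recurrences satisfied by the powers of $a$ along arithmetic progressions, and these are not available for a general $S$.
We do not prove equidistribution for any particular $a$.
Instead, we compare $P$ with the much sparser polynomial
\begin{equation}\label{eq:V}
V(x)=\eta_1x^{s_1}+\ldots+\eta_mx^{s_m},
\end{equation}
where the $\eta_i$ are uniform signs, the $s_i$ are uniform elements of $S$, and all of these are independent.
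We show that if $P(a)$ is far from equidistributed, then $V(a)$ vanishes unusually often.
More precisely, up to a negligible error,
\[
\Big|\P[P(a)=0]-\frac1q\Big|\le C\sqrt{\frac mk}\Big(\P[V(a)=0]-\frac1q\Big).
\]

We then sum over $a$, average over $q$, and apply the prime ideal theorem on \emph{both} sides.
The finite fields disappear.
We find that the expected number of superfluous irreducible factors of $P$ is at most $C\sqrt{m/k}$ times the same quantity for $V$.
Information on irreducible factors was used earlier in \cite{BV22} to prove mixing for most $a$ and $q$, in the case where $S$ is an interval.

This works once $\P[V=0]$ is much smaller than $1/q$, so we can take $m$ of order $\log N$.
The polynomial $V$ has small Mahler measure, and Dobrowolski's theorem allows it only $O((\log N)^3)$ non-cyclotomic factors.
The gain $\sqrt{m/k}$ turns this crude bound into the irreducibility of $P$.
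When $N\le k^A$, we can take $m$ bounded.
Then Schinzel's theory of lacunary polynomials applies to $V$ and yields the sharper estimate.

Cyclotomic factors are handled separately, by an elementary argument about vanishing sums of roots of unity.

\subsection{Organization of the paper}

Section \ref{sc:PIT} relates irreducible factors to roots modulo primes.
The comparison of the two random walks is proved in Section \ref{sc:comparison}, and in Section \ref{sc:factors} it is converted into a comparison between $P$ and $V$.
Section \ref{sc:few} bounds the number of factors of $V$.
Theorems \ref{th:prescribed} and \ref{th:main} are proved in Sections \ref{sc:proof-prescribed} and \ref{sc:proof-main}, and the corollaries in Section \ref{sc:proof-cor}.

\subsection{Notation}

We use $c$ and $C$ for positive constants, which are absolute unless a dependence is shown and need not be the same in different formulas.
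The Mahler measure $M(v)$ of a non-zero $v\in\Z[x]$ is multiplicative, is at least $1$, and is at most the sum of the absolute values of the coefficients.
If the distinct non-cyclotomic irreducible factors of $v$ have multiplicities $e_1,\ldots,e_\ell$, we put
\[
\rho(v)=\sum_{i=1}^\ell\min(e_i,2),
\]
and we set $\rho(0)=0$.
The non-cyclotomic part of $v$ is irreducible if and only if $\rho(v)=1$.

\section{Average number of roots of a fixed polynomial modulo primes}
\label{sc:PIT}

In this section $N$ is larger than a suitable absolute constant, and $b$ is a non-zero integer with $|b|\le e^N$.
We put $L=N^{224}$ and let $\cQ$ be the set of primes in $(L,2L]$ that do not divide $b$.
We write $\E_q$ for the uniform average over $q\in\cQ$.

We call $a\in\F_q$ \emph{admissible} if it is non-zero and its multiplicative order exceeds $2N^2$.
All but $O(N^4)$ elements of $\F_q$ are admissible.
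For $v\in\Z[x]$, we define
\begin{align*}
B_v(q)={}&|\{a\in\F_q\text{ admissible}:v(a)=0\}|\\
&+|\{a\in\F_q\text{ admissible}:v(a)=v'(a)=0\}|.
\end{align*}
Our aim is the following variant of \cite[Proposition 19]{BV19}.
Roots and double roots are combined in the same way in \cite[Section 3]{CGHN}.

\begin{proposition}\label{pr:roots}
Let $v\in\Z[x]$ be non-zero, with $\deg v\le N$ and $M(v)\le e^{2N}$.
Then
\[
\E_q[B_v(q)]\ge\rho(v)-CN^{-2}.
\]
If no prime in $\cQ$ divides all the coefficients of $v$, then also
\[
\E_q[B_v(q)]\le\rho(v)+CN^{-2}.
\]
\end{proposition}

For a number field $K$, let $\Delta_K$ be its discriminant, and let $\pi_K(y)$ be the number of its prime ideals of norm at most $y$.
The next theorem follows from the zero-free half-plane of \cite[Theorem 1.1]{CT} together with \cite[Theorem 1.1]{FSW}.
It is recorded in this form in \cite[Section 3.1]{CGHN}.
Under the Riemann hypothesis for $\zeta_K$ it is classical, with $1/2$ in place of $31/32$, see \cite{LO}.

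\begin{theorem}\label{th:PIT}
For every number field $K$ and every $y>2$,
\[
|\pi_K(y)-\Li(y)|\le Cy^{31/32}\big(\log|\Delta_K|+[K:\Q]\log y\big).
\]
\end{theorem}

\begin{proof}[Proof of Proposition \ref{pr:roots}]
We write
\[
v=ux^j\Phi\,Q_1^{e_1}\cdots Q_\ell^{e_\ell},
\]
where $u\in\Z$, $\Phi$ is a product of cyclotomic polynomials, and the $Q_i$ are distinct non-cyclotomic irreducible polynomials with positive leading coefficients.
Since $\varphi(n)\ge\sqrt{n/2}$, every cyclotomic polynomial $\Phi_n$ dividing $\Phi$ has $n\le2N^2$.
Let $K_i$ be the field generated by a root of $Q_i$, and let $\nu_i(q)$ be the number of prime ideals of $K_i$ of norm $q$.

Put $R=Q_1\cdots Q_\ell$, let $\lambda$ be its leading coefficient, and consider the non-zero integer
\[
J=b\,u\,\lambda\,R(0)\disc(R)\prod_{n\le2N^2}\Res(x^n-1,R),
\]
where $\disc(1)=1$.
The numbers $|u|$, $\lambda$, $|R(0)|$ and $M(R)$ are at most $e^{2N}$.
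We have $|\disc(R)|\le N^NM(R)^{2N}$ by Mahler's inequality, and $|\Res(x^n-1,R)|\le2^NM(R)^n$.
Hence $J$ has at most $CN^5$ prime factors.

Let $q\nmid J$ be a prime.
Every root of $R$ in $\F_q$ is simple and admissible, while $ux^j\Phi$ has no admissible root.
By the Dedekind--Kummer theorem, $Q_i$ has exactly $\nu_i(q)$ roots in $\F_q$.
Therefore
\begin{equation}\label{eq:B-nu}
B_v(q)=\sum_{i=1}^\ell\min(e_i,2)\nu_i(q).
\end{equation}
For an arbitrary prime $q$, the right hand side lies in $[0,2N]$.
The left hand side is always non-negative, and it is at most $2N$ unless $q$ divides all the coefficients of $v$.
So the primes dividing $J$ contribute an error $O(N^6/|\cQ|)$ to each of the claimed inequalities.

If $Q_i$ has degree $d$, leading coefficient $\lambda_i$ and a root $\alpha$, then $\lambda_i\alpha$ is an algebraic integer whose minimal polynomial has discriminant $\lambda_i^{(d-1)(d-2)}\disc(Q_i)$.
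This gives $\log|\Delta_{K_i}|\le CN^3$.
At most $N\sqrt{2L}$ prime ideals of $K_i$ have a norm that is at most $2L$ and is not a prime.
Theorem \ref{th:PIT}, applied to $K_i$ and to $\Q$, now yields
\[
\sum_{\substack{L<q\le2L\\ q\text{ prime}}}\nu_i(q)=|\cQ|+O(N^3L^{31/32}).
\]
We combine this with \eqref{eq:B-nu} and divide by $|\cQ|\ge cL/\log L$.
As $\ell\le N$, the total error is $O(N^4L^{-1/32}\log L)=O(N^{-2})$.
\end{proof}

\section{Comparison estimate}
\label{sc:comparison}

We now show that the deviation of a random subset sum from the uniform distribution is controlled by the return probability of a much shorter walk.

\begin{proposition}\label{pr:comparison}
Let $q$ be a prime, and let $w_1,\ldots,w_k\in\F_q^d$.
Suppose that for each non-zero $\xi\in\F_q^d$ there is at most one $j$ with $\xi\cdot w_j=0$.
Let $m$ be an even integer with $2\le m\le k/16$, and let
\[
Y=\sum_{j=1}^k\delta_jw_j,\qquad Z=\sum_{i=1}^m\eta_iw_{j_i},
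\]
where $\delta_j\in\{0,1\}$, $\eta_i\in\{-1,1\}$ and $j_i\in\{1,\ldots,k\}$ are uniform and independent.
Then for every $y\in\F_q^d$,
\[
\big|\P[Y=y]-q^{-d}\big|\le C\sqrt{\frac mk}\,\big(\P[Z=0]-q^{-d}\big)+e^{-k/8}.
\]
\end{proposition}

The proof uses the level set method of Hal\'asz \cite{Hal}.
Comparison with a lazier walk goes back to \cite{KKS}, and inequalities of this type over finite fields appear in \cite{Map} and \cite{NW}.
We give a full proof, because we need the stated dependence on $m/k$.

For $\xi\in\F_q^d$, we define
\[
\|\xi\|=\Big(\frac1k\sum_{j=1}^k\sin^2(\pi\xi\cdot w_j/q)\Big)^{1/2}.
\]
The bound $|\sin(x+y)|\le|\sin x|+|\sin y|$ and Minkowski's inequality give $\|\xi+\xi'\|\le\|\xi\|+\|\xi'\|$.
We write $n(t)$ for the number of non-zero $\xi$ with $\|\xi\|\le t$.

\begin{lemma}\label{lm:growth}
In the setting of Proposition \ref{pr:comparison}, we have $n(ht)\ge h\,n(t)$ for all $t>0$ and $h\in\Z_{\ge1}$ with $ht\le1/2$.
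\end{lemma}

\begin{proof}
Let $U(t)=\{\xi:\|\xi\|\le t\}$.
If $\xi\neq0$, then the average of $\|\lambda\xi\|^2$ over $\lambda\in\F_q$ is at least $(k-1)/(2k)>1/4$.
Hence $U(1/2)$ contains no non-trivial subgroup.

For $2\le i\le h$, the set $U((i-1)t)+U(t)$ is contained in $U(it)\subset U(1/2)$.
It contains $0$, so it contains its own stabilizer, which must therefore be trivial.
Kneser's theorem \cite[Theorem 5.5]{TV} implies that $|U+U'|\ge|U|+|U'|-1$ whenever $U+U'$ has trivial stabilizer.
Thus $n(it)\ge n((i-1)t)+n(t)$, and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:comparison}]
Put $\wh Y(\xi)=\E[\exp(2\pi i\xi\cdot Y/q)]$, and define $\wh Z$ in the same way.
By independence,
\[
|\wh Y(\xi)|=\prod_{j=1}^k|\cos(\pi\xi\cdot w_j/q)|\le e^{-k\|\xi\|^2/2},
\qquad
\wh Z(\xi)=(1-2\|\xi\|^2)^m.
\]
In particular, $\wh Z\ge0$, as $m$ is even.
Let
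\[
\Sigma=\sum_{\xi\neq0}\wh Z(\xi)=q^d\,\P[Z=0]-1.
\]
By Fourier inversion, it suffices to show that
\begin{equation}\label{eq:goal}
\sum_{\xi\neq0}e^{-k\|\xi\|^2/2}\le C\sqrt{m/k}\;\Sigma+q^de^{-k/8}.
\end{equation}
We set $t_0=1/(2\sqrt m)$ and split the sum into three ranges.

If $\|\xi\|\le t_0$, then $\wh Z(\xi)\ge(1-1/(2m))^m\ge1/2$, so $n(t_0)\le2\Sigma$.
For $0<t\le t_0$, Lemma \ref{lm:growth} with $h=\lfloor t_0/t\rfloor$ gives $n(t)\le(2t/t_0)n(t_0)$.
It follows that $n(\min(t,t_0))\le8t\sqrt m\,\Sigma$ for all $t>0$, and hence
\begin{align*}
\sum_{\substack{\xi\neq0\\ \|\xi\|\le t_0}}e^{-k\|\xi\|^2/2}
&=\int_0^\infty n(\min(t,t_0))\,kte^{-kt^2/2}\,dt\\
&\le8\sqrt m\,\Sigma\int_0^\infty kt^2e^{-kt^2/2}\,dt
\le C\sqrt{m/k}\;\Sigma.
\end{align*}

If $t_0<\|\xi\|\le1/2$, we use $1-u\ge e^{-2u}$ for $0\le u\le1/2$ to get $\wh Z(\xi)\ge e^{-4m\|\xi\|^2}\ge e^{-k\|\xi\|^2/4}$.
Therefore
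\[
e^{-k\|\xi\|^2/2}\le e^{-k/(16m)}\wh Z(\xi)\le C\sqrt{m/k}\;\wh Z(\xi),
\]
and this range also contributes at most $C\sqrt{m/k}\;\Sigma$.

Each $\xi$ with $\|\xi\|>1/2$ contributes at most $e^{-k/8}$.
This proves \eqref{eq:goal}.
\end{proof}

\section{Expected number of irreducible factors of a random polynomial}
\label{sc:factors}

We combine the last two sections to reduce the study of $P$ to that of a polynomial with few terms.

\begin{proposition}\label{pr:transfer}
Let $P$ be as in Theorem \ref{th:prescribed}, with $N$ larger than a suitable absolute constant.
Let $m$ be an even integer such that
\begin{equation}\label{eq:m}
2\le m\le k/16\qquad\text{and}\qquad(k/m)^{m/2}\ge N^{230},
\end{equation}
and let $V$ be the random polynomial \eqref{eq:V}.
Then
\[
\P[\rho(P)\neq1]\le C\sqrt{\frac mk}\;\E[\max(\rho(V)-1,0)]+CN^{-2}.
\]
\end{proposition}

Note that the right hand side does not depend on $F$ or $b$.
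The function $m\mapsto(k/m)^{m/2}$ is increasing on $(0,k/16]$, so \eqref{eq:m} implies
\begin{equation}\label{eq:k}
2^{k/8}\ge N^{230}.
\end{equation}
We first dispose of two degenerate events.

\begin{lemma}\label{lm:degenerate}
Under the assumptions of Proposition \ref{pr:transfer}, we have $\P[V=0]\le N^{-230}$ and $\P[\rho(P)=0]\le CN^{-2}$.
\end{lemma}

\begin{proof}
If $V=0$, then $s_1,\ldots,s_m$ can be split into $m/2$ pairs of equal numbers.
There are at most $m^{m/2}$ ways to pair the indices, and a given pairing has this property with probability $k^{-m/2}$.
The first claim now follows from \eqref{eq:m}.

If $\rho(P)=0$, then $P$ is a product of a constant, a power of $x$ and cyclotomic polynomials.
Hence $x^hP(1/x)=\sigma P(x)$ for some $h\in\{0,\ldots,2N\}$ and $\sigma\in\{-1,1\}$.
Fix $h$ and $\sigma$.
The set $S$ meets at least $(k-1)/2$ of the disjoint pairs $\{s,h-s\}$ with $2s\neq h$.
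For each such pair, the required relation between the coefficients of $x^s$ and $x^{h-s}$ holds with probability at most $1/2$, and these events are independent.
So $\P[\rho(P)=0]\le2(2N+1)2^{-(k-1)/2}$, and \eqref{eq:k} gives the second claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:transfer}]
Fix $q\in\cQ$ and an admissible $a\in\F_q$.
We apply Proposition \ref{pr:comparison} twice, with the vectors indexed by $s\in S$.
First we take $d=1$ and $w_s=a^s\neq0$.
Then we take $d=2$ and $w_s=(a^s,sa^{s-1})$.
The hypothesis holds in the second case because $q>N$, so that
\[
\det(w_s,w_{s'})=(s'-s)a^{s+s'-1}\neq0\qquad\text{for }s\neq s'.
\]
Since $q\nmid b$, the events $P(a)=0$ and $P(a)=P'(a)=0$ both have the form $Y=y$ for a fixed $y$.
The corresponding variables $Z$ are $V(a)$ and $(V(a),V'(a))$.

We add the two inequalities and sum over the admissible $a$.
This gives
\begin{equation}\label{eq:summed}
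\E[B_P(q)]-\kappa_q\le C\sqrt{\frac mk}\,\big(\E[B_V(q)]-\kappa_q\big)+2qe^{-k/8},
\end{equation}
where $\kappa_q$ is $q^{-1}+q^{-2}$ times the number of admissible elements.
We have $\kappa_q=1+O(N^4/L)$, and the last term of \eqref{eq:summed} is $O(N^{-2})$ by \eqref{eq:k}.

Next we average over $q\in\cQ$.
Every non-zero outcome of $P$ satisfies $M(P)\le2(N+1)e^N\le e^{2N}$, so Proposition \ref{pr:roots} gives
\[
\E_q[B_P(q)]\ge\rho(P)-CN^{-2}.
\]
This holds trivially for $P=0$ as well.
If $V\neq0$, then its coefficients and its Mahler measure are bounded by $m\le N$.
In particular, $V$ is non-zero modulo each $q\in\cQ$, and the same proposition gives
\[
\E_q[B_V(q)]\le\rho(V)+CN^{-2}.
\]
If $V=0$, we use $B_V(q)\le4L$.
By Lemma \ref{lm:degenerate}, this event contributes at most $4N^{-6}$ to the expectation.
We conclude from \eqref{eq:summed} that
\[
\E[\rho(P)]-1\le C\sqrt{\frac mk}\;\E[\max(\rho(V)-1,0)]+CN^{-2}.
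\]

As $\rho(P)$ is a non-negative integer,
\[
\P[\rho(P)\neq1]\le\E[|\rho(P)-1|]=\E[\rho(P)]-1+2\,\P[\rho(P)=0].
\]
The second part of Lemma \ref{lm:degenerate} completes the proof.
\end{proof}

\section{Irreducible factors of a polynomial with few terms}
\label{sc:few}

In this section $V=\eta_1x^{s_1}+\ldots+\eta_mx^{s_m}$ is a fixed polynomial, with $m\ge2$, $\eta_i\in\{-1,1\}$ and $s_i\in\{0,\ldots,N\}$.
We need two known bounds for $\rho(V)$.
The first holds for all exponents, and the second for generic ones.

\begin{lemma}\label{lm:Dobrowolski}
If $N\ge16$, then
\[
\rho(V)\le C\Big(\frac{\log N}{\log\log N}\Big)^3\log m.
\]
\end{lemma}

\begin{proof}
We may assume that $V\neq0$.
By Dobrowolski's theorem \cite{Dob}, every non-cyclotomic irreducible $Q\in\Z[x]$ of degree at most $N$ satisfies $\log M(Q)\ge c(\log\log N/\log N)^3$.
The claim follows from $M(V)\le m$ and the multiplicativity of $M$.
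\end{proof}

\begin{lemma}\label{lm:generic}
For every $m\ge3$ there is a constant $C(m)$ with the following property.
If $\rho(V)\ge2$, then $\gamma_1s_1+\ldots+\gamma_ms_m=0$ for some non-zero $\gamma\in\Z^m$ with $\max|\gamma_i|\le C(m)$.
\end{lemma}

This belongs to Schinzel's theory of lacunary polynomials, see \cite{Sch} and \cite{FK}.
We supply a short proof of the form we need.
It combines an idea of Ljunggren \cite{Lju} with the following theorem of Bombieri and Zannier, for which we refer to the appendix of \cite{Sch-book} and to \cite[Theorem 1.6]{BMZ}.

\begin{theorem}\label{th:BZ}
Let $G,H\in\Q[y_1,\ldots,y_m]$ be coprime.
There is a constant $C(G,H)$ such that the following holds.
Let $s\in\Z^m$, and let $\alpha\in\C^\times$ be a number that is not a root of unity.
If $G$ and $H$ both vanish at $(\alpha^{s_1},\ldots,\alpha^{s_m})$, then $\gamma\cdot s=0$ for some non-zero $\gamma\in\Z^m$ with $\max|\gamma_i|\le C(G,H)$.
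\end{theorem}

\begin{proof}[Proof of Lemma \ref{lm:generic}]
Let $C(m)$ be large, and suppose that $\rho(V)\ge2$ but there is no such $\gamma$.
In particular, the $s_i$ are distinct.
For a Laurent polynomial $f$ in any number of variables, we write $f^*$ for the result of inverting all the variables.

The polynomials $G=\sum\eta_iy_i$ and $H=y_1\cdots y_mG^*$ are coprime.
Indeed, $G$ is irreducible, and at the point where $(\eta_iy_i)_i=(1,\ldots,1,1-m)$ we have $G=0$ and $H\neq0$.
By Theorem \ref{th:BZ}, all common zeros of $V$ and $V^*$ in $\C^\times$ are roots of unity.

Since $\rho(V)\ge2$, we can write $V=V_1V_2$ in $\Z[x]$, where each $V_i$ has a root $\alpha_i\in\C^\times$ that is not a root of unity.
Put $W=V_1V_2^*$.
Then $W$ vanishes at $\alpha_1$ and at $1/\alpha_2$, whereas $V^*(\alpha_1)\neq0$ and $V(1/\alpha_2)\neq0$.
Hence
\begin{equation}\label{eq:not-associate}
W\text{ is associate to neither $V$ nor $V^*$ in }\Q[x,x^{-1}].
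\end{equation}
On the other hand, $WW^*=VV^*$.
Comparing constant terms, we see that the squares of the coefficients of $W$ add up to $m$.
So $W=\sum_{j=1}^nc_jx^{s_{m+j}}$ for some $n\le m$ and some integers $c_j$ and $s_{m+j}$.

We lift this identity to several variables.
Let $E$ be the $\Q$-vector space with generators $e_1,\ldots,e_{m+n}$ and with the relation $e_g-e_h=e_i-e_j$ for each quadruple of indices such that $s_g-s_h=s_i-s_j$.
The $e_i$ generate a free abelian group $\Gamma\subset E$, and $e_i\mapsto s_i$ defines a homomorphism $\psi:\Gamma\to\Z$.
In the Laurent polynomial ring $\Q[\Gamma]$, consider
\[
\wt V=\sum_{i=1}^m\eta_iy^{e_i},\qquad\wt W=\sum_{j=1}^nc_jy^{e_{m+j}}.
\]
The element $\wt W\wt W^*-\wt V\wt V^*$ is mapped to $0$ by $y^e\mapsto x^{\psi(e)}$.
It is supported on the set of differences $e_g-e_h$, and $\psi$ is injective on this set by construction.
Therefore $\wt W\wt W^*=\wt V\wt V^*$.

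The number of possible systems of relations defining $E$ is bounded in terms of $m$.
If $e_1,\ldots,e_m$ were linearly dependent, they would thus satisfy a non-trivial integer relation with coefficients bounded in terms of $m$, and so would $s_1,\ldots,s_m$.
Hence they are independent, and we can extend them to a basis of $E$.
After dividing this basis by a suitable positive integer $D$, we obtain a basis of a lattice containing $\Gamma$.
In the corresponding variables, $\wt V=\eta_1z_1^D+\ldots+\eta_mz_m^D$, which is irreducible because $m\ge3$.
The units of a Laurent polynomial ring are its monomials, so $\wt V$ is irreducible in $\Q[\Gamma]$ too.

By unique factorization, $\wt W\wt W^*$ has exactly two irreducible factors, $\wt V$ and $\wt V^*$.
As $\wt W$ and $\wt W^*$ have equally many, $\wt W$ is associate to $\wt V$ or to $\wt V^*$.
Applying $\psi$, we contradict \eqref{eq:not-associate}.
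\end{proof}

\section{Proof of Theorem \ref{th:prescribed}}
\label{sc:proof-prescribed}

We may assume that $N$ is large, since otherwise both claims are trivial for large enough constants.

For the first claim, we take $m=2\lceil100\log N\rceil$.
The claim is again trivial if $k<16m$.
Otherwise $(k/m)^{m/2}\ge16^{100\log N}\ge N^{230}$, so \eqref{eq:m} holds.
Proposition \ref{pr:transfer} and Lemma \ref{lm:Dobrowolski} give
\[
\P[\rho(P)\neq1]\le C\sqrt{\frac mk}\Big(\frac{\log N}{\log\log N}\Big)^3\log m+CN^{-2}
\le C(\log N)^{7/2}k^{-1/2},
\]
where we also used $k\le N+1$.

For the second claim, we may assume that $A\ge1$ and that $k$ is large in terms of $A$.
Then \eqref{eq:m} holds with $m=2\lceil231A\rceil$.
For a fixed non-zero $\gamma\in\Z^m$, the random exponents in \eqref{eq:V} satisfy $\sum\gamma_is_i=0$ with probability at most $1/k$.
By Lemma \ref{lm:generic}, we have $\P[\rho(V)\ge2]\le C(A)/k$.
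On this event we bound $\rho(V)$ by Lemma \ref{lm:Dobrowolski}, and we get
\[
\E[\max(\rho(V)-1,0)]\le C(A)(\log k)^3k^{-1}.
\]
Proposition \ref{pr:transfer} now gives $\P[\rho(P)\neq1]\le C(A)(\log k)^3k^{-3/2}$, and the theorem is proved.

\medskip

We end the section with the example promised in the introduction.
Let $S=\{1,\ldots,k\}$, $b=1$ and $n=2^{k+1}$.
Let $Y_1,\ldots,Y_n$ be a list in which each outcome of $\sum\delta_sx^s$ appears twice, and let $p_1<\ldots<p_n$ be the first $n$ primes.
For $i\neq j$, choose $1\le u<p_i$ with $up_j\equiv1\pmod{p_i}$, and put $E_{ij}(y)=1+y+\ldots+y^{up_j-1}$.
This polynomial is $0$ modulo $\Phi_{p_j}(y)$ and $1$ modulo $\Phi_{p_i}(y)$.
If we set
\[
F(x)=-\sum_{i=1}^nY_i(x)\prod_{j\neq i}E_{ij}(x+3),
\]
then $F+Y_i$ is divisible by the non-cyclotomic irreducible polynomial $\Phi_{p_i}(x+3)$.
So every outcome of \eqref{eq:P} has two such factors.
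The degree of $F$ and the logarithm of its largest coefficient are at most $C^k$, so we may take $N\le C^k$.

If Lehmer's conjecture is used in place of Dobrowolski's theorem, the first error term in Theorem \ref{th:prescribed} becomes $C(\log N)^{1/2}(\log\log N)k^{-1/2}$, which nearly matches this example.

\section{Proof of Theorem \ref{th:main}}
\label{sc:proof-main}

The polynomial $P_S$ has the form \eqref{eq:P}, with $F=1$ and $b=1$ in the first model, and with $F=1-\sum_{s\in S}x^s$ and $b=2$ in the second.
Its constant term is $1$.
So it is irreducible over $\Z$ as soon as its non-cyclotomic part is irreducible and it has no cyclotomic factor.
In view of Theorem \ref{th:prescribed}, it remains to prove the following estimate.

\begin{proposition}\label{pr:cyclotomic}
For every set $S\subset\Z_{\ge1}$ with $k\ge1$ elements,
\[
\P[P_S\text{ vanishes at some root of unity}]\le Ck^{-1/2}.
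\]
\end{proposition}

A union bound over all orders would be too wasteful.
For instance, $P_S$ takes the same value at all roots of unity whose order divides every element of $S$.
We will only count roots of minimal order, using the structure of vanishing sums of roots of unity.
Related arguments can be found in \cite{CJ}, \cite{FS} and \cite{Kal}.

Let $\zeta_n$ be a primitive $n$th root of unity, and let $r(n)$ be the dimension of the $\Q$-span of $\{\zeta_n^s:s\in S\}$.

\begin{lemma}\label{lm:rank}
For every polynomial $P$ of the form \eqref{eq:P} and every $n\ge1$,
\[
\P[P(\zeta_n)=0]\le C2^{-r(n)}\sqrt{r(n)/k}.
\]
\end{lemma}

\begin{proof}
Choose $I\subset S$ such that the numbers $\zeta_n^s$ for $s\in I$ form a basis of the span.
We may assume that $F(\zeta_n)$ lies in the span, as otherwise the probability is $0$.
In this basis, $P(\zeta_n)=0$ is a system of $r(n)$ linear equations indexed by $I$.
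The equation indexed by $i$ involves $\delta_i$, and it involves no other $\delta_s$ with $s\in I$.

Each $\delta_s$ occurs in at least one equation, so some equation involves at least $k/r(n)$ variables.
By the Erd\H{o}s--Littlewood--Offord inequality \cite{Erd}, it holds with probability at most $C\sqrt{r(n)/k}$.
Let $i$ be its index, and condition on $\delta_i$ and on all $\delta_s$ with $s\notin I$.
Each of the other $r(n)-1$ equations then determines a different one of the remaining variables.
They all hold with conditional probability at most $2^{1-r(n)}$.
\end{proof}

Put $T=S\cup\{0\}$, and let $p$ be a prime.
We say that $e\ge1$ is a \emph{branching level} at $p$ if there is a residue class modulo $p^{e-1}$ all of whose $p$ subclasses modulo $p^e$ meet $T$.
We say that $n$ is \emph{relevant} if, for every prime $p\mid n$, the exponent of $p$ in $n$ is a branching level at $p$.

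\begin{lemma}\label{lm:relevant}
\begin{enumerate}
\item If $n$ is the least positive integer with $P_S(\zeta_n)=0$, then $n$ is relevant.
\item For every $r\ge1$, there are at most $\exp(Cr/\log(2r))$ relevant integers $n$ with $r(n)=r$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both parts we consider a prime $p\mid n$ and write $n=p^en'$ with $p\nmid n'$.
We also write $\zeta_n=\omega\theta$, where $\omega$ has order $p^e$ and $\theta$ has order $n'$.
The minimal polynomial of $\omega$ over $\Q(\theta)$ is $\Phi_{p^e}(y)=\sum_{i=0}^{p-1}y^{ip^{e-1}}$.

For the first part, put $X_0=1$ and
\[
c_j=\sum_{\substack{s\in T\\ s\equiv j\ (\mathrm{mod}\ p^e)}}X_s\theta^s,\qquad0\le j<p^e.
\]
Since $\sum c_j\omega^j=0$, the polynomial $\sum c_jy^j$ is the product of $\Phi_{p^e}$ and a polynomial of degree less than $p^{e-1}$.
This means that $c_j$ depends only on $j$ modulo $p^{e-1}$.
If $e$ is not a branching level, then each class modulo $p^{e-1}$ has a subclass that misses $T$, so all the $c_j$ vanish.
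Then $P_S(\theta)=\sum c_j=0$, contrary to the minimality of $n$.

For the second part, let $n$ be relevant with $r(n)=r$, and suppose that $e$ is the $h$th smallest branching level at $p$.
The number of classes modulo $p^j$ that meet $T$ is non-decreasing in $j$, and it grows by at least $p-1$ at each branching level.
So $T$ meets at least $1+(h-1)(p-1)$ classes modulo $p^{e-1}$.

The $\Q(\theta)$-spans of the numbers $\omega^s$, with $s$ in the different classes modulo $p^{e-1}$, form a direct sum.
Each class that meets $T$ contributes at least one dimension to the span of $\{\omega^s:s\in T\}$.
A class all of whose subclasses meet $T$ contributes $p-1$.
Hence $\{\zeta_n^s:s\in T\}$ spans a space of dimension at least $h(p-1)$ over $\Q(\theta)$, and therefore also over $\Q$.
This shows that $h(p-1)\le r+1$.

The number of possibilities for $n$ is thus at most
\[
\prod_{p\le r+2}\Big(1+\frac{r+1}{p-1}\Big)
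\le\exp\Big(\sum_{p\le r+2}\sqrt{\frac{r+1}{p-1}}\Big)
\le\exp(Cr/\log(2r)).
\]
Here we used $\log(1+u)\le\sqrt u$ and Chebyshev's bound for the number of primes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:cyclotomic}]
By the two lemmas, the probability is at most
\[
\sum_{n\text{ relevant}}\P[P_S(\zeta_n)=0]
\le Ck^{-1/2}\sum_{r\ge1}\exp(Cr/\log(2r))\,2^{-r}\sqrt r,
\]
and the last series converges.
\end{proof}

\section{Proofs of Corollaries \ref{cr:block} and \ref{cr:several}}
\label{sc:proof-cor}

\begin{proof}[Proof of Corollary \ref{cr:block}]
We may assume that $N$ is large and $k\ge(\log N)^7$.
We have $P(0)=F(0)\neq0$, so by Theorem \ref{th:prescribed} we only need to exclude cyclotomic factors.
Such a factor $\Phi_n$ has $n\le2N^2$.
Since $S$ is an interval, $r(n)=\min(\varphi(n),k)$.
By Lemma \ref{lm:rank}, the probability that there is one is at most
\[
Ck^{-1/2}\sum_{n\ge1}2^{-\varphi(n)}\sqrt{\varphi(n)}+CN^22^{-k}\le Ck^{-1/2}.\qedhere
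\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:several}]
Give the variables independent uniform weights $w_1,\ldots,w_n\in\{1,\ldots,k^2\}$.
Two distinct monomials have the same weight with probability at most $k^{-2}$.
We can therefore fix weights for which the elements of $S$ have $k$ distinct weights.
These form a set $S'\subset\{1,\ldots,k^2D\}$.

Let $G$ be the random polynomial in the statement.
Then $G(x^{w_1},\ldots,x^{w_n})$ has the same law as $P_{S'}$.
By Theorem \ref{th:main}, it is enough to show that $G$ is irreducible whenever this specialization is.

If the specialization is irreducible, then $G\neq1$.
Suppose that $G=G_1G_2$, where neither factor is a unit.
The constant term of $G$ is $1$, so both factors are non-constant.
Since $G$ has a single term of largest weight, so do $G_1$ and $G_2$, and these terms have positive weight.
Both factors therefore remain non-constant after the substitution $y_i=x^{w_i}$, which is a contradiction.
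\end{proof}

\begin{thebibliography}{99}

\bibitem{BSKK} L. Bary-Soroker, D. Koukoulopoulos and G. Kozma, \emph{Irreducibility of random polynomials: general measures}, Invent. Math. 233 (2023), 1041--1085.

\bibitem{BSK17} L. Bary-Soroker and G. Kozma, \emph{Is a bivariate polynomial with $\pm1$ coefficients irreducible? Very likely!}, Int. J. Number Theory 13 (2017), 933--936.

\bibitem{BSK} L. Bary-Soroker and G. Kozma, \emph{Irreducible polynomials of bounded height}, Duke Math. J. 169 (2020), 579--598.

\bibitem{BBK} G. Blachar, E. Breuillard and G. Kozma, \emph{Galois groups of random polynomials of large degree}, arXiv:2609.40123.

\bibitem{BMZ} E. Bombieri, D. Masser and U. Zannier, \emph{Anomalous subvarieties---structure theorems and applications}, Int. Math. Res. Not. IMRN (2007), no. 19.

\bibitem{BV19} E. Breuillard and P. P. Varj\'u, \emph{Irreducibility of random polynomials of large degree}, Acta Math. 223 (2019), 195--249.

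\bibitem{BV22} E. Breuillard and P. P. Varj\'u, \emph{Cut-off phenomenon for the $ax+b$ Markov chain over a finite field}, Probab. Theory Related Fields 184 (2022), 85--113.

\bibitem{CGHN} Y. Cao, X.-S. Gao, Q.-L. Huang and J. Nie, \emph{Irreducibility testing of sparse polynomials over integers is NP-hard and probabilistic polynomial time}, arXiv:2610.37179.

\bibitem{CJ} J. H. Conway and A. J. Jones, \emph{Trigonometric diophantine equations (On vanishing sums of roots of unity)}, Acta Arith. 30 (1976), 229--240.

\bibitem{CT} Cureton and Thorner, preprint on the quasi-Riemann hypothesis for Dedekind zeta functions, version 2 (2026). Quoted from \cite[Section 3.1]{CGHN}.

\bibitem{Dob} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979), 391--401.

\bibitem{Erd} P. Erd\H{o}s, \emph{On a lemma of Littlewood and Offord}, Bull. Amer. Math. Soc. 51 (1945), 898--902.

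\bibitem{FK} M. Filaseta and A. Kalogirou, \emph{On the irreducibility of the non-cyclotomic part of most $0,1$-polynomials with few terms}, arXiv:2508.12242.

\bibitem{FS} M. Filaseta and A. Schinzel, \emph{On testing the divisibility of lacunary polynomials by cyclotomic polynomials}, Math. Comp. 73 (2004), 957--965.

\bibitem{FSW} Frei, Sofos and Widmer, preprint on effective prime ideal estimates under a zero-free half-plane (2026). Quoted from \cite[Section 3.1]{CGHN}.

\bibitem{Hal} G. Hal\'asz, \emph{Estimates for the concentration function of combinatorial number theory and probability}, Period. Math. Hungar. 8 (1977), 197--211.

\bibitem{KKS} J. Kahn, J. Koml\'os and E. Szemer\'edi, \emph{On the probability that a random $\pm1$-matrix is singular}, J. Amer. Math. Soc. 8 (1995), 223--240.

\bibitem{Kal} A. Kalogirou, \emph{Irreducibility of random lacunary $0,1$-polynomials}, arXiv:2410.10035.

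\bibitem{Kog} C. Kogler, \emph{The Odlyzko--Poonen conjecture on irreducibility of random polynomials}, arXiv:2609.26771.

\bibitem{Kon} S. V. Konyagin, \emph{On the number of irreducible polynomials with $0,1$ coefficients}, Acta Arith. 88 (1999), 333--350.

\bibitem{LO} J. C. Lagarias and A. M. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in: Algebraic number fields, Academic Press, 1977, 409--464.

\bibitem{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{Lju} W. Ljunggren, \emph{On the irreducibility of certain trinomials and quadrinomials}, Math. Scand. 8 (1960), 65--70.

\bibitem{Map} K. Maples, \emph{Singularity of random matrices over finite fields}, arXiv:1012.2372.

\bibitem{NW} H. H. Nguyen and M. M. Wood, \emph{Random integral matrices: universality of surjectivity and the cokernel}, Invent. Math. 228 (2022), 1--76.

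\bibitem{OP} A. M. Odlyzko and B. Poonen, \emph{Zeros of polynomials with $0,1$ coefficients}, Enseign. Math. (2) 39 (1993), 317--348.

\bibitem{Sch} A. Schinzel, \emph{Reducibility of lacunary polynomials XII}, Acta Arith. 90 (1999), 273--289.

\bibitem{Sch-book} A. Schinzel, \emph{Polynomials with special regard to reducibility}, with an appendix by U. Zannier, Cambridge University Press, 2000.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\bibitem{VX} P. P. Varj\'u and M. W. Xu, \emph{A random polynomial with multiplicative coefficients is almost surely irreducible}, arXiv:2511.04240.

\end{thebibliography}
\end{document}
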